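\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Rot}{\mathrm{Rot}}
\newcommand{\Mob}{\text{\rm M\"ob}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Ant}{\mathrm{Ant}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title{The Kernel Subgroup Conjecture for $S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

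\begin{abstract}
We prove that the M\"obius group is not a maximal closed subgroup of the
group of orientation-preserving homeomorphisms of $S^2$. This answers a
question of Le Roux. The construction works in every dimension $d\ge 2$,
and it disproves all three parts of the kernel subgroup conjecture of
Kwakkel and Tal. We also show that their conjecture is true for
diffeomorphisms: exactly seven closed groups containing the rotations of
$S^2$ are closures of groups of $C^1$ diffeomorphisms.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Following a scheme proposed by Ghys \cite{gh}, Giblin and Markovic
\cite{g-m} classified the closed transitive groups of circle
homeomorphisms which contain a nonconstant path. They showed in
particular that $\mathrm{PSL}(2,\mathbb R)$ is a maximal closed subgroup.
Le Roux \cite{lr} later proved that the volume-preserving homeomorphisms
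form a maximal closed subgroup in dimensions two and higher. He asked
whether $\mathrm{PSL}(2,\mathbb C)$ is maximal on $S^2$, and whether area
and the antipodal map account for all proper closed transitive groups on
$S^2$ other than Lie groups \cite[Questions 1 and 2]{lr}. Kwakkel and Tal
\cite{k-t} (see also \cite{k}) drew up a list of seven closed groups
containing the rotations, asked whether it is complete, and made a
precise conjecture about the groups lying above the conformal and
projective groups. The strongest result on the conformal case known to us
is due to Lakatos and Tal \cite{l-t}: a group of $C^1$ diffeomorphisms
which strictly contains $\mathrm{PSL}(2,\mathbb C)$ is $4$-transitive and
has an element of positive entropy.

Here we settle the conjecture both for diffeomorphisms and for
homeomorphisms. The two answers are opposite.

To state them, let $\Homeo$ be the group of orientation-preserving
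homeomorphisms of $S^2$ with the uniform topology.

\begin{defn}
A {\em homogeneous group} is a closed subgroup of $\Homeo$ which contains
$\Rot=\mathrm{SO}(3)$. The {\em standard} ones are
\begin{equation}\label{list}
\Rot,\quad \Mob,\quad \Lin,\quad \Ant\cap\Area,\quad \Area,\quad
\Ant,\quad \Homeo.
\end{equation}
Here $\Mob=\mathrm{PSL}(2,\mathbb C)$, the group
$\Lin=\mathrm{SL}(3,\mathbb R)$ acts by $x\mapsto Ax/|Ax|$, $\Area$
consists of the area-preserving maps, and $\Ant$ is the centralizer of
the antipodal map.
\end{defn}

The {\em kernel subgroup conjecture} \cite[\S1.3]{k-t} consists of three
assertions about a homogeneous group $G$:
\begin{enumerate}
\item[(K1)] if $\Mob\subsetneq G$, then $G=\Homeo$;
\item[(K2)] if $\Lin\subsetneq G\subset\Ant$, then $G=\Ant$;
\item[(K3)] if $\Lin\subset G\not\subset\Ant$, then $G=\Homeo$.
\end{enumerate}
In \cite{l-t} the first of these is posed for closures of groups of
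diffeomorphisms. The following notion lets us discuss both versions
together.

\begin{defn}
The {\em smooth part} $G^{\sm}$ of a homogeneous group $G$ is the closure
of the group of $C^1$ diffeomorphisms belonging to $G$.
\end{defn}

We shall prove that $G^{\sm}$ is always standard, so that (K1)--(K3) hold
when $G=G^{\sm}$. We shall then prove that each of (K1)--(K3) has
infinitely many counterexamples, and that both of Le Roux's questions
have negative answers.

The method for the first result comes from the work of Gotay, Grundling
and Hurst \cite{g-g-h} on obstructions to quantizing $S^2$. They observed
that a Lie algebra of polynomial observables containing
$\mathrm{so}(3)$ is a sum of spaces of spherical harmonics, and that
brackets of harmonics of extreme weight then leave very few
possibilities for it. We carry this argument over from Hamiltonian
vector fields to all vector fields, and apply it to a ``tangent space''
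of $G$. Lie algebras of spherical vector fields were studied earlier by
Lukatskii \cite{lu}, and we claim no priority for the purely algebraic
step. The counterexamples need a separate construction, which enlarges a
Lie group without enlarging its tangent space.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Maximality and Non-Maximality Theorems}

Regard $S^2$ as the unit sphere in $\mathbb R^3$, and let $J$ be rotation
by a right angle in its tangent planes. Write $\cH_l$ for the real
spherical harmonics of degree $l$, and for $l\ge1$ put
\[
P_l=\nabla\cH_l,\qquad T_l=J\nabla\cH_l,\qquad
\cV=\bigoplus_{l\ge1}\,(P_l\oplus T_l).
\]
By the Hodge decomposition, the spaces $P_l\oplus T_l$ are the isotypic
components of the action of $\Rot$ on vector fields. Thus $\cV$ is the
Lie algebra of $\Rot$-finite vector fields, and $T_1=\mathrm{so}(3)$. The
fields in $T_l$ are divergence-free. The antipodal map acts on $P_l$ by
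$(-1)^l$ and on $T_l$ by $(-1)^{l+1}$.

\begin{prop}\label{alg}
A Lie subalgebra of $\cV$ which contains $T_1$ is one of
\[
T_1,\quad T_1\oplus P_1,\quad T_1\oplus P_2,\quad
\bigoplus_{l\ \mathrm{odd}}T_l,\quad \bigoplus_l T_l,\quad
\bigoplus_{l\ \mathrm{odd}}T_l\oplus\bigoplus_{l\ \mathrm{even}}P_l,
\quad \cV.
\]
\end{prop}

The bracket computations are carried out in Appendix A. These seven
algebras consist of the fields in $\cV$ whose flows lie in the seven
groups \eqref{list}, taken in the same order.

\begin{thm}\label{smooth}
The smooth part of every homogeneous group is standard.
\end{thm}

\begin{proof}
Let $\fg$ be the set of continuous vector fields $X$ on $S^2$ such that
\[
\inf_{g\in G}\ \sup_{x\in S^2}|g(x)-x-tX(x)|=o(t)\qquad(t\to0).
\]
It contains $T_1$ and is closed in the supremum norm. If $g_t$ and $g'_t$
realize this estimate for $X$ and $X'$, then $g_tg'_t$ realizes it for
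$X+X'$, because $X$ is uniformly continuous. So $\fg$ is a vector space.
Conjugating $g_t$ shows that $k_*\fg=\fg$ for every $C^1$ diffeomorphism
$k\in G$.

If $X\in\fg$ is smooth, then $(g_{t/n})^n$ converges uniformly to the
time $t$ flow of $X$, by the usual error estimate for Euler's method.
This flow therefore lies in $G$. Commutators of flows show that the
smooth members of $\fg$ form a Lie algebra. Hence $\fg\cap\cV$ appears in
Proposition~\ref{alg}, and by the Peter--Weyl theorem it is dense in
$\fg$. Let $H$ be the corresponding standard group. We show that
$G^{\sm}=H$.

A smooth field whose flow lies in $H$ is a uniform limit of fields in
$\fg\cap\cV$, so its flow lies in $G^{\sm}$. Approximating time-dependent
fields by piecewise autonomous ones, we see that $G^{\sm}$ contains every
smooth isotopy in $H$ starting at the identity. This gives
$H\subset G^{\sm}$ for the three connected Lie groups. For the other four
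we identify $\Ant$ with the homeomorphism group of $\mathbb RP^2$ and use
two known facts. First, the orientation-preserving diffeomorphisms of
$S^2$ and the diffeomorphisms of $\mathbb RP^2$ form connected groups
\cite{sm,e-e}, as do their area-preserving subgroups, by Moser's argument
\cite{mo}. Second, a homeomorphism of a closed surface is a uniform limit
of diffeomorphisms, and these can be taken to preserve area if it does.
(This is due to Munkres, Oh and Sikorav; see \cite[\S\S1 and 5]{mu},
which includes the nonorientable case.) So $H\subset G^{\sm}$ in all
cases.

Conversely, let $k\in G$ be a $C^1$ diffeomorphism, so that
$k_*T_1\subset\fg$. Note that a homeomorphism commuting with $\Rot$ is
$\pm\id$, since it sends each $x$ to a fixed point of the stabilizer of
$x$.

If $H$ is one of the Lie groups, $k\,\Rot\,k^{-1}$ is a compact subgroup
of $H$ isomorphic to $\Rot$. Maximal compact subgroups of $H$ are
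conjugate, and automorphisms of $\Rot$ are inner. So after multiplying
$k$ by an element of $H$ we may assume that it commutes with $\Rot$. As
it preserves orientation, it is then the identity.

If $H\subset\Area$, then $\int X\varphi=0$ for all $X\in\fg$ and all
$C^1$ functions $\varphi$, by density. A field $X\in k_*T_1$ generates a
$C^1$ flow $\psi_t$ in $k\,\Rot\,k^{-1}$, and
$\frac{d}{dt}\int\varphi\circ\psi_t=\int X(\varphi\circ\psi_t)=0$. Thus
$k\,\Rot\,k^{-1}$ preserves area. The pullback of area by $k$ is
therefore rotation-invariant, and $k\in\Area$.

If $H\subset\Ant$, every field in $k_*T_1$ is antipodally invariant. Then
$k^{-1}(-\id)k$ commutes with $\Rot$, so it equals $-\id$, and
$k\in\Ant$.

In each case $k\in H$, and hence $G^{\sm}\subset H$.
\end{proof}

We now drop differentiability. Nothing in what follows is special to
surfaces, so let $M$ be $S^d$ or $\mathbb RP^d$, $d\ge2$, with the round
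metric of curvature one. Let $\Lambda$ be either the full conformal group
of $M=S^d$, or the group of transformations of $M$ induced by
$\mathrm{GL}(d+1,\mathbb R)$.

By the Cartan decomposition, each $R\in\Lambda$ has the form
\begin{equation}\label{cartan}
R=O\,a\,O',\qquad a=\diag(r_1,\dots,r_d),\qquad
1\ge r_1\ge\dots\ge r_d>0,
\end{equation}
where $O,O'$ are isometries and $a$ is written in a fixed chart. In the
conformal case the chart is stereographic and the $r_i$ are equal. In the
projective case $a$ is induced by $\diag(1,r_1,\dots,r_d)$, and we use
the chart $(x_1/x_0,\dots,x_d/x_0)$ on each component of $\{x_0\ne0\}$. A
sequence in $\Lambda$ leaves every compact set exactly when $r_d\to0$.

\begin{lem}\label{collapse}
For $0<\tau<1$ there is a compact set $C(\tau)\subset\Lambda$ with the
following property. If $R\notin C(\tau)$, there is a point $q$ such that
for every $x\in M$ the sets $R\,B(q,\tau)$ and $R\,B(x,\tau)$ are at
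distance less than $\tau$.
\end{lem}

\begin{proof}
We may take $R=a$ and let $r_d\to0$. In the conformal case every
$\tau$-ball contains a point at distance at least $\tau/2$ from the pole
of the chart, and the images of such points tend uniformly to the origin.
In the projective case let $q$ be the last basis vector. Every
$\tau$-ball contains a unit vector $v$ with $|v_0|$ bounded below in
terms of $\tau$. The vector $q+\frac\tau4v$ represents a point of
$B(q,\tau)$. The matrix $A=\diag(1,r_1,\dots,r_d)$ sends it to
$r_dq+\frac\tau4Av$, whose angle with $Av$ tends uniformly to zero
because $|Av|\ge|v_0|$.
\end{proof}

In particular, a sequence in $\Lambda$ which converges uniformly to a
homeomorphism stays in a compact set. So $\Lambda$ is closed in the
homeomorphism group of $M$, and inherits from it the Lie topology.

The homeomorphisms we want will be limits of relations. By a {\em frame}
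we mean a homeomorphism $g$ of $M$ together with a finite topological
triangulation of $M$. Its $d$-simplices are indexed by {\em cells} $c$
and are denoted $c^+$, and we put $c^-=g(c^+)$. The {\em relation} of the
frame is
\[
F=\bigcup_c\,c^+\times c^-\subset M\times M.
\]
It contains the graph of $g$. Two cells $c,e$, possibly equal, are
{\em adjacent} if $c^+$ meets $e^+$, or equivalently if $c^-$ meets
$e^-$. A {\em gap} of the frame is a number $\tau>0$ such that
$\dist(c^\sigma,e^\sigma)>\tau$ for all nonadjacent $c,e$ and both signs
$\sigma$. If $U$ is a symmetric neighborhood of the identity in
$\Lambda$, we call a triple $(\sigma,R,\sigma')$, consisting of two signs
and an element of $\Lambda$, {\em $U$-admissible} when
$\sigma\ne\sigma'$ or $R\notin U$.

The next result replaces a frame by one with small, thoroughly interlaced
cells.

\begin{prop}\label{refine}
Let a frame with relation $F$, a number $\eps\in(0,1)$ and a compact set
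$C^*\subset\Lambda$ be given. Then there exist a new frame, a symmetric
open neighborhood $U$ of the identity in $\Lambda$ whose elements move
points by less than $\eps$, a compact set $C\supset C^*$, and nonempty
sets $I^\sigma(x)$ of new cells $(x\in M,\ \sigma=\pm)$, with the
following properties.
\begin{enumerate}
\item[(i)] If $c\in I^\sigma(x)$, then $c^\sigma\subset B(x,\eps)$. The
sets $I^+(x)\cap I^-(y)$ with $(x,y)\in F$ are nonempty, and every new
cell belongs to one of them.
\item[(ii)] If $R\in U$, then $Rc^\sigma$ meets $c^\sigma$ for every new
cell $c$ and each $\sigma$.
\item[(iii)] If $(\sigma,R,\sigma')$ is $U$-admissible and $R\in C$, then
$Rc^\sigma$ meets $e^{\sigma'}$ whenever $c\in I^\sigma(x)$ and
$e\in I^{\sigma'}(Rx)$.
\item[(iv)] If $(\sigma,R,\sigma')$ is $U$-admissible and
$c_1,c_2\in I^\sigma(x)$, then there are adjacent new cells $e_1,e_2$
such that $Rc_j^\sigma$ meets $e_j^{\sigma'}$ for $j=1,2$.
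\end{enumerate}
\end{prop}

Observe that no bound on $R$ is imposed in (iv). The construction
occupies Appendix B. Granting it, we can prove our main result.

\begin{thm}[Non-Maximality Theorem]\label{main}
Let $L$ be a closed subgroup of $\Lambda$, and let $h_1,\dots,h_m$ be
homeomorphisms of $M$ which are not in $L$. Then there is a homeomorphism
$f\notin\Lambda$, arbitrarily close to the identity, such that no $h_j$
lies in the closure of the group generated by $L$ and $f$. When $M=S^d$,
$f$ can be chosen not to commute with the antipodal map.
\end{thm}

\begin{proof}
Give $M\times M$ the maximum metric, and identify maps with their graphs.
For $h\in\{h_1,\dots,h_m\}$ and $E\subset M\times M$ set
\[
\|E\|_h=\sup\{\dist(x,h^{-1}y):(x,y)\in E\}.
\]
Since $L$ is closed, there is $\delta\in(0,1/200)$ such that
\begin{equation}\label{far}
\|R\|_h>2\delta\qquad\text{for all $R\in L$ and all such $h$.}
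\end{equation}
Let $\omega$ be a common nondecreasing modulus of continuity for the maps
$h_j^{-1}$. If $E$ lies in the $\eps$-neighborhood of $E'$, then
$\|E\|_h\le\|E'\|_h+\eps+\omega(\eps)$.

We construct frames with maps $g_n$, relations $F_n$ and gaps $\tau_n$,
together with numbers $\eps_n>0$ satisfying
\begin{equation}\label{eps}
2\eps_n+\omega(2\eps_n)\le2^{-n}\delta\qquad(n\ge0).
\end{equation}
Frame $0$ has $g_0=\id$ and cells of diameter at most $2\eps_0$, where
$\eps_0$ is as small as we please. Let $\rho$ be the diameter of one of
these cells. Given frame $n$, choose a gap $\tau_n\le\eps_n$ so small
that $g_n^{\pm1}$ send points at distance at most $\tau_n$ to points at
distance at most $\eps_n$. Choose $\eps_{n+1}$ satisfying \eqref{eps} and
\[
\eps_{n+1}<\tau_n/4,\qquad \eps_{n+1}\le2^{-n-1}\rho/10.
\]
Apply Proposition~\ref{refine} with $\eps=\eps_{n+1}$, and with $C^*$ the
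union of $C(\tau_n/2)$ and the isometry group. This produces frame $n+1$
and sets $U_{n+1}$, $C_{n+1}$.

Let $V_n$ be the closed $\tau_n$-neighborhood of $F_n$. By (i), the sets
$c^\pm$ of frame $n$ have diameter at most $2\eps_n$, and $F_{n+1}$ lies
in the $\eps_{n+1}$-neighborhood of $F_n$. Hence $V_{n+1}\subset V_n$,
and every $(x,y)\in V_n$ satisfies $\dist(y,g_nx)\le4\eps_n$ and
$\dist(x,g_n^{-1}y)\le4\eps_n$. The compact set $\bigcap V_n$ therefore
meets each horizontal and each vertical fiber exactly once. It is the
graph of a homeomorphism $f$, which is within $4\eps_0$ of the identity.

By a {\em word} we mean an expression
\[
w=R_k\,t^{s_k}R_{k-1}\cdots R_1\,t^{s_1}R_0,\qquad
R_i\in\Lambda,\quad s_i=\pm .
\]
For a relation $E$, let $w(E)$ be the composite relation obtained by
substituting $E$ for $t^+$ and its transpose for $t^-$. Thus in $w(F_n)$
the symbol $t^s$ allows a jump from any point of a set $c^s$ to any point
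of $c^{-s}$. Put $s_0=s_1$ and $s_{k+1}=s_k$, with $s_0=s_1=+$ if $k=0$.
For $n\ge1$, call $w$ {\em $n$-reduced} if all the triples
$(-s_i,R_i,s_{i+1})$, $0\le i\le k$, are $U_n$-admissible. This just says
that $w$ has no subword $t^{-s}R\,t^s$ with $R\in U_n$.

Our plan is to turn an approximation of $h$ by a word in $F_n$ into an
approximation by a word in $F_{n-1}$. This takes three lemmas. In them,
cells and the sets $I^\sigma(x)$ refer to frame $n\ge1$ unless otherwise
stated.

\begin{lem}\label{cancel}
For each word $w$ with coefficients in $L$ there is an $n$-reduced word
$w'$ with coefficients in $L$ such that $w'(F_n)\subset w(F_n)$.
\end{lem}

\begin{proof}
Let $R\in U_n$ and $x\in c^s$. By (ii) there is $y\in c^{-s}$ with
$Ry\in c^{-s}$. So the relation defined by $t^{-s}R\,t^s$ contains
$(x,x)$, and hence the whole diagonal. Deleting such a subword and
multiplying the two neighboring coefficients can therefore only shrink
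$w(F_n)$. Repeat until no such subword is left.
\renewcommand{\qedsymbol}{$\triangledown$}
\end{proof}

\begin{lem}\label{shadow}
If $w$ is $n$-reduced and all $R_i\in C_n$, then $w(F_{n-1})$ lies in the
$\eps_n$-neighborhood of $w(F_n)$.
\end{lem}

\begin{proof}
A pair $(y_0,x_{k+1})\in w(F_{n-1})$ comes with points $x_i,y_i$ such
that $x_{i+1}=R_iy_i$ and, for $1\le i\le k$, the pair $(x_i,y_i)$ lies
in $F_{n-1}$ or its transpose according to the sign $s_i$. By (i) we can
choose
\[
c_0\in I^{-s_0}(y_0),\qquad
c_i\in I^{s_i}(x_i)\cap I^{-s_i}(y_i),\qquad
c_{k+1}\in I^{s_{k+1}}(x_{k+1}).
\]
By (iii) there are points $y_i'\in c_i^{-s_i}$ with
$R_iy_i'\in c_{i+1}^{s_{i+1}}$ for $0\le i\le k$. Then $(y_0',R_ky_k')$
belongs to $w(F_n)$, and it is within $\eps_n$ of $(y_0,x_{k+1})$ by (i).
\renewcommand{\qedsymbol}{$\triangledown$}
\end{proof}

The products formed in Lemma~\ref{cancel} might be very large, and then
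Lemma~\ref{shadow} would not apply. The third lemma excludes this for the
words that concern us.

\begin{lem}\label{bounded}
If $w$ is $n$-reduced and $\|w(F_n)\|_h\le2\delta$, then all
$R_i\in C_n$.
\end{lem}

\begin{proof}
Write $g=g_n$, $\tau=\tau_{n-1}$ and $\beta=5\delta$. We trace points
back to the beginning of the word by means of the homeomorphisms
\[
\lambda_{i+1}^{s_{i+1}}=(R_ig^{s_i}\cdots g^{s_1}R_0)^{-1},\qquad
\lambda_i^{-s_i}=\lambda_{i+1}^{s_{i+1}}R_i\qquad(0\le i\le k).
\]
The two extreme ones are $\id$ and $w(g)^{-1}$. The latter is within
$2\delta$ of $h^{-1}$, since $w(g)\subset w(F_n)$. By \eqref{eps}, both
extreme maps send sets of diameter at most $2\eps_0$ to sets of diameter
at most $\beta$. For $1\le i\le k$ we have $\lambda_i^+=\lambda_i^-g$,
and so
\begin{equation}\label{label}
\lambda_i^+(c^+)=\lambda_i^-(c^-)\qquad\text{for every cell $c$.}
\end{equation}
We prove three estimates, each for all of the maps $\lambda_i^\sigma$.

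First,
\begin{equation}\label{one}
\diam\lambda_i^\sigma(c^\sigma)\le\beta .
\end{equation}
This has been noted for the extreme maps. For $1\le i\le k$, all points
of the set \eqref{label} are related by $w(F_n)$ to one and the same
point: at the $i$th occurrence of $t$ jump to a fixed point of
$c^{-s_i}$, and follow $g^{\pm1}$ at the others. So this set has diameter
at most $4\delta$.

Second,
\begin{equation}\label{two}
\diam\lambda_i^\sigma(c_1^\sigma\cup c_2^\sigma)\le4\beta
\qquad\text{if }c_1,c_2\in I^\sigma(x).
\end{equation}
Indeed, $\lambda_i^\sigma=\lambda_j^{\sigma'}R$ for a $U_n$-admissible
triple $(\sigma,R,\sigma')$, where $(j,R)$ is either $(i+1,R_i)$ or
$(i-1,R_{i-1}^{-1})$. Take $e_1,e_2$ as in (iv). Consecutive members of
the sequence
\[
\lambda_i^\sigma(c_1^\sigma),\quad\lambda_j^{\sigma'}(e_1^{\sigma'}),
\quad\lambda_j^{\sigma'}(e_2^{\sigma'}),\quad\lambda_i^\sigma(c_2^\sigma)
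\]
intersect, so \eqref{two} follows from \eqref{one}.

Third,
\begin{equation}\label{three}
\dist(\lambda_i^\sigma y_1,\lambda_i^\sigma y_2)\le12\beta
\qquad\text{if }\dist(y_1,y_2)<\tau/2 .
\end{equation}
Again we may assume $1\le i\le k$. For $j=1,2$ choose a cell $c_j$ with
$y_j\in c_j^\sigma$. By (i), $c_j\in I^+(x_j^+)\cap I^-(x_j^-)$ for some
point $(x_j^+,x_j^-)\in D_j^+\times D_j^-$, where $D_j$ is a cell of
frame $n-1$. As $\dist(x_1^\sigma,x_2^\sigma)<\tau/2+2\eps_n<\tau$, the
cells $D_1$ and $D_2$ are adjacent. Pick $z\in D_1^-\cap D_2^-$. Then
$(x_j^+,z)\in F_{n-1}$, so there are cells
$c_j'\in I^+(x_j^+)\cap I^-(z)$. In view of \eqref{label}, we obtain
\eqref{three} by applying \eqref{two} to the pairs $(c_1,c_1')$,
$(c_1',c_2')$, $(c_2',c_2)$, with the signs $+,-,+$ respectively.

Now suppose $R_i\notin C_n$. Then $R_i\notin C(\tau/2)$; let $q$ be given
by Lemma~\ref{collapse}. For any $x$ there are $u\in B(q,\tau/2)$ and
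$v\in B(x,\tau/2)$ with $\dist(R_iu,R_iv)<\tau/2$. Apply \eqref{three} to
$(q,u)$ and $(v,x)$ with the map $\lambda_i^{-s_i}$, and to $(R_iu,R_iv)$
with the map $\lambda_{i+1}^{s_{i+1}}$. We find that $\lambda_i^{-s_i}$
sends all of $M$ into a ball of radius $36\beta<1$. This is impossible
for a homeomorphism of $M$.
\renewcommand{\qedsymbol}{$\triangledown$}
\end{proof}

Suppose now that $h$ is in the closure of the group generated by $L$ and
$f$. Then $\|w(f)\|_h<\delta$ for some word $w$ with coefficients in $L$
and with no subword $t^{-s}\,\id\,t^s$. For large $N$ this word is
$N$-reduced. The compact sets $w(V_N)$ decrease to $w(f)$, so also
$\|w(F_N)\|_h<\delta$ for large $N$. Thus for $n=N$ we have an
$n$-reduced word $w_n$ with coefficients in $L$ such that
\begin{equation}\label{descent}
\|w_n(F_n)\|_h\le(1+2^{-n})\delta .
\end{equation}
For any such word, Lemmas~\ref{bounded} and \ref{shadow} together with
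\eqref{eps} give
\[
\|w_n(F_{n-1})\|_h\le(1+2^{-n+1})\delta .
\]
If $n\ge2$, Lemma~\ref{cancel} then supplies a word $w_{n-1}$ with the
same properties at level $n-1$. Descending in this way we reach
$\|w_1(F_0)\|_h\le2\delta$. But $F_0$ contains the diagonal, so
$w_1(F_0)$ contains the element $w_1(\id)$ of $L$. This contradicts
\eqref{far}.

Finally, let $w$ be $t^+$ or, if $M=S^d$, the word $t^-(-\id)\,t^+$.
Lemma~\ref{shadow} applies to $w$ for every $n$. Hence $w(F_0)$ lies in
the closed $(\rho/10)$-neighborhood of $w(f)$. Now $w(F_0)$ contains two
pairs $(x,y)$, $(x,y')$ with $\dist(y,y')=\rho$. So $w(f)$ sends two
points at distance at most $\rho/5$ to points at distance at least
$4\rho/5$, and is not $2$-Lipschitz. Elements of $\Lambda$ near the
identity are $2$-Lipschitz, so $f\notin\Lambda$ if $\eps_0$ is small.
The second word shows that $f^{-1}(-\id)f\ne-\id$.
\end{proof}

Returning to $S^2$ and combining the two theorems, we obtain:

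\begin{thm}\label{final}
Each of {\rm(K1)}, {\rm(K2)} and {\rm(K3)} is true when $G=G^{\sm}$, and
each fails for infinitely many homogeneous groups $G$. Each of $\Rot$,
$\Mob$ and $\Lin$ is the smooth part of infinitely many homogeneous
groups which are not Lie groups.
\end{thm}

\begin{proof}
The first assertion follows from Theorem~\ref{smooth} by inspection of
\eqref{list}.

Let $L$ be $\Rot$, $\Mob$ or $\Lin$. Choose one $h_j\in H\setminus L$ for
each standard group $H\not\subset L$, and let $G$ be the closed group
given by Theorem~\ref{main}. As $f$ is near the identity,
$G\subset\Homeo$. We have $G\ne L$ and $G\not\subset\Ant$, while
$G^{\sm}=L$ by Theorem~\ref{smooth}. This disproves (K1) and (K3). To
disprove (K2), apply Theorem~\ref{main} on $\mathbb RP^2$ with
$L=\Lambda$ and $h_1$ not projective, and take orientation-preserving
lifts. In each case we obtain infinitely many groups by repeating the
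construction with the earlier maps $f$ added to the list of $h_j$.

If a homogeneous group $G$ is a Lie group, the natural map
$\Rot/\Rot_x\to G/G_x$ is a diffeomorphism. Then $G$ acts smoothly on the
standard sphere, and $G=G^{\sm}$. So the groups just constructed are not
Lie groups.
\end{proof}

The failure of (K1) answers Le Roux's second question. The same examples
answer his first. They are proper, closed and transitive, and are not Lie
groups. Since they contain $\Mob$, they preserve no probability measure
and are $2$-transitive, so they are not conjugate into $\Area$ or $\Ant$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Discussion}

Counterexamples to (K1) have to be very irregular. Suppose that
$G\supset\Mob$, and that some $g\in G$ has an invertible, nonconformal
derivative $A$ at a single point. In a stereographic chart we may assume
that this point is $0$ and that $g$ fixes $0$ and $\infty$. The maps
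$x\mapsto g(rx)/r$ belong to $G$ and converge to $A$ uniformly on $S^2$
as $r\to0$. So $G$ contains the flow $A\,\mathrm{SO}(2)A^{-1}$, which is
generated by a nonconformal Lipschitz vector field on $S^2$. Then
$\fg\ne T_1\oplus P_1$, and the proof of Theorem~\ref{smooth} gives
$G=\Homeo$. In particular, a proper closed subgroup containing $\Mob$ has
no quasiconformal elements other than M\"obius transformations.

Theorem~\ref{main} shows that the circle is exceptional among spheres:
the maximality theorem of \cite{g-m} fails on every $S^d$ with $d\ge2$.
The hypothesis $d\ge2$ enters in Step 1 of Appendix B, where finitely
many points are moved past one another by a small homeomorphism. On the
circle the cyclic order forbids this.

Several of our tools are borrowed. Describing homeomorphisms by relations
between small cells is familiar from generic topological dynamics
\cite{a-h-k}, and Lemma~\ref{shadow} is a form of the shadowing of
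pseudo-orbits. The extension property in Step 1 of Appendix B is a
qualitative version of a lemma of Nitecki and Shub \cite{n-s}. The
additional difficulty here is that words of every length must be
controlled at once, with coefficients which may be arbitrarily close to
the identity or arbitrarily large. Properties (ii) and (iv) of
Proposition~\ref{refine} deal with these two extremes.

We have not classified all homogeneous groups, and some natural questions
remain. Our construction ignores area; is $\Rot$ maximal among the closed
subgroups of $\Ant\cap\Area$? Can the map $f$ in Theorem~\ref{main} be
H\"older continuous? Does Theorem~\ref{smooth} remain true with
bi-Lipschitz maps in place of $C^1$ diffeomorphisms?

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\appendix

\section{Subalgebras Containing $\mathrm{so}(3)$}

This appendix proves Proposition~\ref{alg}. For Hamiltonian fields the
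argument gives a short version of \cite[Proposition 3]{g-g-h}, on which
it is modeled.

Let $\fa\supset T_1$ be a subalgebra of $\cV$. It is $\Rot$-invariant,
and the $\cH_l$ are absolutely irreducible and inequivalent. By Schur's
lemma there are real subspaces $E_l\subset\mathbb R\oplus\mathbb RJ$ such
that $\fa$ is spanned by the fields $\zeta\nabla h$ with $\zeta\in E_l$
and $h\in\cH_l$.

Put $\mu_l=l(l+1)$ and $\{h,h'\}=J\nabla h\cdot\nabla h'$. Let
$X=(b+aJ)\nabla h$ and $X'=(b'+a'J)\nabla h'$, with $h\in\cH_l$ and
$h'\in\cH_m$. From $\dv X=-\mu_lbh$ and
$\dv[X,X']=X\dv X'-X'\dv X$ we get
\begin{equation}\label{div}
\dv[X,X']=(\mu_l-\mu_m)\,bb'\,\nabla h\cdot\nabla h'
-(\mu_m\,ab'+\mu_l\,a'b)\{h,h'\}.
\end{equation}

Let $x,y,z$ be the coordinates on $\mathbb R^3$ and set
$u=x+\mathrm iy$. Then $u^l$ and $zu^{l-1}$ are complex harmonics of
degree $l$, and $\{z,u\}=\pm\mathrm iu$. Call a triple $(k,l,m)$ of
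positive integers {\em linked} if the alternating form
$\int\{h,h'\}h''$ is nonzero on $\cH_k\times\cH_l\times\cH_m$. This
condition is symmetric in $k,l,m$, and says that $\{\cH_k,\cH_l\}$ has a
nonzero component in $\cH_m$. The triple $(k,l,k+l-1)$ is linked, because
$\{u^k,zu^{l-1}\}$ is a nonzero multiple of $u^{k+l-1}$. In particular
$(1,l,l)$ is linked. So is $(3,l,l)$ for $l\ge2$. Indeed,
$\int\{5z^3-3z,u^l\}\bar u^l$ is a nonzero multiple of
\[
\int_{-1}^1(5z^2-1)(1-z^2)^l\,dz
=\Big(\frac5{2l+3}-1\Big)\int_{-1}^1(1-z^2)^l\,dz .
\]

\medskip

{\em Case 1: $P_1\subset\fa$.} Suppose that $0\ne b+aJ\in E_l$ for some
$l\ge2$. Put $Y=(b+aJ)\nabla h$, where $h\in\cH_l$ and $\{z,h\}\ne0$. By
\eqref{div},
\begin{equation}\label{boost}
\dv[\nabla z,Y]=(2-\mu_l)\,b\,\nabla z\cdot\nabla h-2a\{z,h\}.
\end{equation}
By parity, the component of this function in $\cH_l$ is $-2a\{z,h\}$. The
field $\nabla z$ is conformal, so $J[\nabla z,Y]=[\nabla z,JY]$, and the
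divergence of this field has component $-2b\{z,h\}$ in $\cH_l$. These two
facts show that the component of $[\nabla z,Y]$ in $P_l\oplus T_l$ is
\[
-\frac2{\mu_l}\,J(b+aJ)\nabla\{z,h\}.
\]
Hence $E_l=\mathbb R\oplus\mathbb RJ$. Now take $Y=\nabla p_l(z)$ in
\eqref{boost}, where $p_l$ is the Legendre polynomial. Since
\[
\nabla z\cdot\nabla p_l=(1-z^2)p_l'=\frac{\mu_l}{2l+1}(p_{l-1}-p_{l+1}),
\]
both $E_{l-1}$ and $E_{l+1}$ are nonzero. Induction in both directions
gives $\fa=\cV$. So in this case $\fa$ is $T_1\oplus P_1$ or $\cV$.

\medskip

{\em Case 2: $E_1=\mathbb RJ$.} If $b+aJ\in E_l$ with $ab\ne0$, then by
\eqref{div} the algebra $\fa$ contains fields with divergence
$-2\mu_lab\{h,h'\}$ for all $h,h'\in\cH_l$. As $(l,l,1)$ is linked, this
contradicts $E_1=\mathbb RJ$. Thus each $E_l$ is $0$, $\mathbb R$ or
$\mathbb RJ$.

If $T_k\subset\fa$ and $(k,l,m)$ is linked, then $E_l=E_m$. To see this,
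note that $E_l=\mathbb RJ$ implies $E_m=\mathbb RJ$ because
$[J\nabla h,J\nabla h']=\pm J\nabla\{h,h'\}$, that $E_l=\mathbb R$
implies $E_m=\mathbb R$ by \eqref{div}, and that $l$ and $m$ may be
interchanged.

Suppose that $T_k\subset\fa$ for some $k\ge2$. The triple $(k,k,3)$ gives
$T_3\subset\fa$, and then $(3,l,l+2)$ gives $E_{l+2}=E_l$ for all
$l\ge1$. The three choices $E_2=0,\ \mathbb RJ,\ \mathbb R$ yield the
fourth, fifth and sixth algebras in the proposition.

Otherwise the divergence-free part of $\fa$ is $T_1$. If $P_l\subset\fa$,
then $l\ge2$, and $[P_l,P_l]\subset T_1$ by \eqref{div}. Consider the
complex fields $X=\frac1l\nabla u^l$ and $Y=\nabla(zu^{l-1})$. From
$\nabla u\cdot\nabla u=-u^2$, $\nabla u\cdot\nabla z=-uz$ and
$\nabla z\cdot\nabla z=1-z^2$ we find
\[
Xu=-u^{l+1},\quad Xz=-zu^l,\quad Yu=-lzu^l,\quad Yz=(1-lz^2)u^{l-1},
\]
and therefore $[X,Y]z=(2-l)u^{2l-1}$. Fields in $T_1$ send $z$ to linear
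functions, so $l=2$. Thus $\fa$ is $T_1$ or $T_1\oplus P_2$, and the
proof is complete.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{On the Refinement of a Frame}

We prove Proposition~\ref{refine} in five steps. After choosing small
cells which are well distributed in $F$, we spread each of them over a
random family of tiny tiles, which gives (ii) and (iii). We then pinch
the cells together near a finite set, which gives (iv).

\medskip

{\em Step 1.} There is $\eta\in(0,\eps/100)$ with the following extension
property. If $z_1,\dots,z_m,z_1',\dots,z_m'$ are any number of distinct
points with $\dist(z_j,z_j')<7\eta$, then some homeomorphism which moves
points by less than $\eps/4$ sends each $z_j$ to $z_j'$.

To see this, take a fine triangulation of $M$. For $0\le i\le d$, the
open stars in its barycentric subdivision of the barycenters of the
$i$-simplices form a family of disjoint connected open sets. These $d+1$
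families cover $M$. Arrange that all stars have diameter less than
$\eps/(4d+4)$, let $7\eta$ be a Lebesgue number, and assign each pair
$z_j,z_j'$ to a star containing it. The compactly supported
homeomorphisms of a connected manifold of dimension at least two are
transitive on tuples of distinct points. So for each family there is a
homeomorphism which preserves its stars, is the identity elsewhere, sends
$z_j$ to $z_j'$ for the pairs assigned to that family, and fixes both
points of every other pair. The composite of these $d+1$ maps is as
required.

Let $g$ be the map of the given frame. For each of its cells $D$, choose
a finite subset of the interior of $D^+\times D^-$ which is $\eta$-dense
in $D^+\times D^-$ and projects injectively to both factors. Changing $g$
in the interior of each $D^+$, we obtain a homeomorphism $g'$ whose graph
lies in $F$ and contains all these finite sets. Now take a triangulation
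with $d$-simplices $S_c^+$ so fine that $S_c^+$ and $S_c^-=g'(S_c^+)$
have diameter less than $\eta$. The indices $c$ will be the new cells;
let $N$ be their number. Choose $p_c^+\in S_c^+$, put
$p_c^-=g'(p_c^+)$, and define
\[
I^\sigma(x)=\{c:\dist(p_c^\sigma,x)<2\eta\}.
\]
Since $(p_c^+,p_c^-)\in F$, and since the graph of $g'$ is $\eta$-dense
in $F$, the second sentence of (i) holds. In particular each
$I^\sigma(x)$ is nonempty. Let $U$ be a relatively compact symmetric open
neighborhood of the identity in $\Lambda$ whose elements move points by
less than $\eta$.

\medskip

{\em Step 2.} Choose a finite set $\Pi\subset M$ such that any $d+1$ of
its points are linearly independent and every ball of radius $\eta$
contains at least $2d^2+d+1$ of them. We claim that there are
$\kappa\in(0,1)$ and a compact set $C'\subset\Lambda$ such that, if
$R\notin C'$, every $Y\subset\Pi$ with $2d^2+d+1$ elements contains a
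point $y$ for which
\begin{equation}\label{cone}
\Lip\big(R|_{B(y,\kappa)}\big)\le\kappa^{-1}\dist(Ry,\Pi).
\end{equation}

If not, there are a fixed $Y$ and a sequence $R_j\to\infty$ such that
\eqref{cone} fails, with $\kappa=1/j$, at every $y\in Y$. Write
$R_j=O_ja_jO_j'$ as in \eqref{cartan}, and pass to a subsequence along
which $O_j$, $O_j'$ and the $r_i$ converge. Let $O'=\lim O_j'$. Discard
the points $y\in Y$ for which $O'y$ is outside the charts; there are at
most $d$ of them. On a fixed ball about each remaining $y$, the Lipschitz
constant of $R_j$ is $O(r_1)$, where $r_1=r_1(j)\le1$. Moreover $R_jy$
converges, and its limit must belong to $\Pi$ because \eqref{cone} fails.

As $r_d\to0$, these limits lie on one hyperplane, so there are at most
$d$ of them. At least $2d^2+1$ points $y$ remain, and there are at most
two charts. Hence some $d+1$ of these points have the same limit
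$p\in\Pi$ and are sent by $O'$ into the same chart. Among them there are
$y,y'$ with $\dist(R_jy,R_jy')\ge br_1$ for some $b>0$ and all large $j$.
In the conformal case any two will do. In the projective case the $d+1$
points $O'y$ are affinely independent in the chart, and we take two with
different first coordinates. For large $j$, the point of $\Pi$ nearest to
$R_jy$ and to $R_jy'$ is $p$, so one of the two is at distance at least
$br_1/2$ from $\Pi$. Then \eqref{cone} holds at $y$ or $y'$, a
contradiction.

Set $C=C^*\cup C'\cup\overline U$.

\medskip

{\em Step 3.} Let $\theta<\eta$ be small, and in particular less than a
third of the least distance between points of $\Pi$. The Voronoi regions
of a maximal $\theta$-separated subset of $M$ will be called {\em tiles},
and the points of that subset their {\em centers}. There are
$O(\theta^{-d})$ tiles. Each is convex, has diameter at most $2\theta$,
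and has a bounded number of faces. So the $\theta^2$-neighborhood of the
union of their boundaries has volume $O(\theta)$. A tile is {\em usable}
if its distance from $\Pi$ exceeds $\theta$. Its {\em core} consists of
its points at distance at least $\theta^2/2$ from its boundary.

Give each usable tile a $+$color and a $-$color, all chosen independently
and uniformly from the $N$ new cells. We claim that for small $\theta$
some outcome has the following property.
\begin{enumerate}
\item[$(*)$] Let $R\in C$ and $x\in M$, let $c,e$ be new cells, and
suppose that $(\sigma,R,\sigma')$ is $U$-admissible or that
$(\sigma,c)=(\sigma',e)$. Then there is $y\in B(x,\eta)$ with
$Ry\in B(Rx,\eta)$ such that $y$ is in the core of a tile of
$\sigma$-color $c$ and $Ry$ is in the core of a tile of $\sigma'$-color
$e$.
\end{enumerate}

The elements of $C$ are uniformly bi-Lipschitz. Fix a finite cover of $M$
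by balls $B$, independent of $\theta$, such that $B$ and all $RB$ with
$R\in C$ have diameter less than $\eta$. Choose a finite set
$\mathcal N\subset C$ which is $\theta^3$-dense in $C$ for the uniform
distance, and such that $\mathcal N\setminus U$ is $\theta^3$-dense in
$C\setminus U$. Since $\Lambda$ is a Lie group acting smoothly, the size
of $\mathcal N$ can be bounded by a power of $1/\theta$.

For each $R\in\mathcal N$ and each $B$, choose successively
$m=\lfloor1/\theta\rfloor$ points $y_j\in B$ subject to three conditions:
\begin{itemize}
\item $y_j$ and $Ry_j$ lie in usable tiles, at distance at least
$\theta^2$ from their boundaries;
\item no tile occurs for two different values of $j$;
\item if $R\notin U$, then $y_j$ and $Ry_j$ lie in different tiles.
\end{itemize}
At each choice the first two conditions exclude a set of volume
$O(\theta)+O(m\theta^d)=O(\theta)$. The third excludes at most the set
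$\{y:\dist(y,Ry)\le2\theta\}$. Its volume tends to zero with $\theta$,
uniformly for $R$ in the compact set $C\setminus U$, because the fixed
set of a nontrivial element of $\Lambda$ has measure zero. So the choices
can be made when $\theta$ is small.

Fix also $\sigma,\sigma',c,e$ as in $(*)$. The $m$ events ``the tile of
$y_j$ has $\sigma$-color $c$ and the tile of $Ry_j$ has $\sigma'$-color
$e$'' are independent, and each has probability at least $N^{-2}$. The
probability that none occurs is at most $(1-N^{-2})^m$. This is
exponentially small in $1/\theta$, whereas the number of choices of
$(R,B,\sigma,\sigma',c,e)$ grows polynomially. So for small $\theta$
there is a coloring for which one of the events occurs in every case. To
deduce $(*)$, take $B\ni x$ and approximate $R$ by an element of
$\mathcal N$, chosen outside $U$ if $R\notin U$. The error $\theta^3$ is
less than $\theta^2/2$, so $Ry_j$ is still in the core. Fix such a
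$\theta$ and such a coloring.

\medskip

{\em Step 4.} Fix a sign $\sigma$. For each usable tile of $\sigma$-color
$c$ whose center is within $5\eta$ of $p_c^\sigma$, pair an interior
point of $S_c^\sigma$ with that center. For each $y\in\Pi$ and each $c$
with $\dist(y,p_c^\sigma)<5\eta$, pair an interior point of $S_c^\sigma$
with a point of $B(y,\theta/2)$. All these points can be taken distinct,
and paired points are less than $7\eta$ apart. Apply the extension
property from Step 1. The image of $S_c^\sigma$ now contains a
neighborhood of each center paired with one of its points. Stretch this
neighborhood radially over the core, by a homeomorphism supported in the
tile. The resulting homeomorphism $\alpha^\sigma$ moves points by less
than $\eps/4+2\theta$, and:
\begin{enumerate}
\item[(a)] $\alpha^\sigma(S_c^\sigma)$ contains the core of every tile of
$\sigma$-color $c$ whose center is within $5\eta$ of $p_c^\sigma$;
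\item[(b)] $\alpha^\sigma(S_c^\sigma)$ meets $B(y,\theta/2)$ for every
$y\in\Pi$ within $5\eta$ of $p_c^\sigma$.
\end{enumerate}
The sets $\alpha^\pm(S_c^\pm)$ and the map
$\alpha^-g'(\alpha^+)^{-1}$ form a frame. Let $\tau'$ be a gap of it.

\medskip

{\em Step 5.} Choose $\nu\in(0,\kappa/2)$ with $16\nu/\kappa<\tau'$. Let
$\psi$ be the homeomorphism which is the identity outside the balls
$B(y,\theta)$, $y\in\Pi$, and is radial in each of them, acting on the
radius by $r\mapsto\nu r$ on $[0,\theta/2]$ and affinely on
$[\theta/2,\theta]$. At distance $r\in(0,\theta)$ from $\Pi$, the inverse
$\psi^{-1}$ stretches radial directions by at most
$\max(1,\theta/2r)$, and angular directions by at most
$\sin\theta/\sin r$. So its local Lipschitz constant at any $z\notin\Pi$
is at most $4/\dist(z,\Pi)$. It follows that
\begin{equation}\label{pinch}
\diam\psi^{-1}B\big(z,b\dist(z,\Pi)\big)\le16\,b
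\qquad(0<b\le1/2).
\end{equation}

Define the new frame by $c^\sigma=\psi\alpha^\sigma(S_c^\sigma)$, with
the map $\psi\alpha^-g'(\psi\alpha^+)^{-1}$. If $c\in I^\sigma(x)$, then
every point of $c^\sigma$ is within $3\eta+\eps/4+3\theta<\eps$ of $x$.
This completes the proof of (i).

The map $\psi$ is the identity on usable tiles, so (a) holds for the sets
$c^\sigma$. Suppose that in $(*)$ we have $c\in I^\sigma(x)$ and
$e\in I^{\sigma'}(Rx)$. The two tiles provided there have centers within
$3\eta+\theta<5\eta$ of $p_c^\sigma$ and $p_e^{\sigma'}$ respectively.
Hence $y\in c^\sigma$ and $Ry\in e^{\sigma'}$. This proves (iii). It also
proves (ii), on taking $(\sigma',e)=(\sigma,c)$ and $x=p_c^\sigma$, since
$c\in I^\sigma(Rx)$ for $R\in U$.

For $R\in C$, property (iv) follows from (iii) with
$e_1=e_2\in I^{\sigma'}(Rx)$. Let $R\notin C$, and choose
$y\in\Pi\cap B(x,\eta)$ satisfying \eqref{cone}. By (b), both
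$c_1^\sigma$ and $c_2^\sigma$ meet
$\psi B(y,\theta/2)\subset B(y,\nu)$, say at $y_1$ and $y_2$. By
\eqref{cone}, the points $Ry_1$ and $Ry_2$ lie in the ball about $Ry$ of
radius $(\nu/\kappa)\dist(Ry,\Pi)$. By \eqref{pinch}, their images under
$\psi^{-1}$ are less than $\tau'$ apart. Choose cells $e_j$ with
$Ry_j\in e_j^{\sigma'}$. Then the sets
$\alpha^{\sigma'}(S_{e_j}^{\sigma'})$, $j=1,2$, are less than $\tau'$
apart, so $e_1$ and $e_2$ are adjacent. This proves (iv), and with it
Proposition~\ref{refine}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
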